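\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hd}{\dim_{\mathrm H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Dimension of classical Schottky limit sets]{Explicit bounds on the Hausdorff dimension of classical Schottky limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit set of every classical Schottky group, of any rank, has Hausdorff dimension at most $1.9$. This gives an explicit value for the universal bound whose existence was conjectured by Phillips and Sarnak and established by Doyle. We also show that the bound cannot be lowered to $1.77$. The proofs divide a fundamental polyhedron into tiles and estimate the bottom of the spectrum on one tile at a time. All computations can be checked by hand.
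\end{abstract}
\maketitle

\section{Introduction}

Take $2g$ pairwise disjoint closed round disks $D_1,D_1',\dots,D_g,D_g'$ in the Riemann sphere, with $g\ge2$. For each $i$ choose a M\"obius map that sends the exterior of $D_i$ onto the interior of $D_i'$. The group $\Gamma$ generated by these maps is a \emph{classical Schottky group}. Its limit set $\Lambda(\Gamma)$ is a Cantor set, and we are interested in how large this set can be.

The question goes back to the nineteenth century, because $\hd\Lambda(\Gamma)$ is the exponent of convergence of the Poincar\'e series of $\Gamma$. W.~Burnside~\cite{Bur} expected the series of exponent $1$ to converge for all such groups. This is false, and the dimension can exceed $1$ (see~\cite{Aka}). If the round disks are replaced by Jordan domains, one obtains general Schottky groups. Not all of them are classical~\cite{Mar}, and their dimensions come arbitrarily close to $2$.

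Put
$$
U=\sup\{\hd\Lambda(\Gamma)\colon \Gamma\text{ is a classical Schottky group}\},
$$
with no restriction on the rank. R.~Phillips and P.~Sarnak~\cite{PS} proved that the analogous supremum on the sphere $S^n$ is less than $n$ when $n\ge3$, and conjectured that $U<2$. P.~Doyle~\cite{Doy} proved the conjecture by Rayleigh's cutting method. His theorem is an existence statement, and it leaves the problem of finding a numerical bound. To our knowledge, no explicit number below $2$ has been shown to bound $U$. Our main result supplies one.

\begin{theorem}\label{thm:upper}
Every classical Schottky group $\Gamma$ satisfies $\hd\Lambda(\Gamma)\le 1.9$.
\end{theorem}

In particular, a rigorous lower bound above $1.9$ for the dimension of a Schottky group certifies that the group is not classical, whichever generators are chosen. Theorem~\ref{thm:upper} follows from an inequality in which the disks are allowed to touch.

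\begin{theorem}\label{thm:neumann}
Let $P$ be the complement in $\HH^3$ of finitely many pairwise disjoint open half-spaces. Then
$$
\int_P|\nabla f|^2\ \ge\ 0.19\int_P f^2\qquad\text{for all } f\in C_c^\infty(\HH^3).
$$
\end{theorem}

The best earlier lower bound for $U$ of which we are aware is about $1.75$. It goes back to Phillips and Sarnak (see~\cite{PS,Doy}). We improve it slightly.

\begin{theorem}\label{thm:lower}
There is a classical Schottky group $\Gamma$ with $\hd\Lambda(\Gamma)>1.77$.
\end{theorem}

Thus $1.77<U\le1.9$. We do not determine the exact value of $U$.

Our strategy has a parallel in the work of A.~Dudko, I.~Gorbovickis and W.~Tucker~\cite{DGT} on Julia sets, which builds on C.~McMullen's eigenvalue algorithm~\cite{McM}. They observe that a one-sided bound on the dimension requires no expansion. One partitions the space into tiles, replaces each weight by its worst value on a tile, and certifies the resulting spectral bound with a test vector, by Collatz's inequality~\cite{Col}. A single certificate then covers a whole set of parameters, parabolic ones included.

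The present problem requires similar uniformity, since the number of disks is unbounded and the disks may nearly touch. We need an analogue of the opposite side of Collatz's inequality for the Laplacian, with a vector field in place of the test vector. Our tiles are chosen so that at most two disks matter at any point. The worst case over all configurations then reduces to three inequalities in one variable.

Section~\ref{sec:general} recalls the passage from dimension to spectrum and states the test inequality. Section~\ref{sec:partition} constructs the tiles. Theorems~\ref{thm:upper} and~\ref{thm:neumann} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Two elementary lemmas are proved in the Appendix.

Several ingredients are borrowed. The reduction to a Neumann problem, the idea of cutting the polyhedron, and the use of Apollonian packings come from~\cite{PS,Doy}. Decomposition according to the nearest boundary plane is standard in volume estimates (see for example~\cite{Miy}). Doyle's theorem itself is not used, so our argument also gives a new proof of it.

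\section{Upper bounds on the Hausdorff dimension}\label{sec:general}

\subsection{Schottky polyhedra}

We use the hyperboloid model, in which $\HH^m$ is the upper sheet of $\{\la X,X\ra=-1\}$ in $\R^{m,1}$. A function $\ell=\la\,\cdot\,,v\ra$ on $\HH^m$ is called \emph{linear}. It satisfies
\begin{equation}\label{eq:linear}
\nabla^2\ell=\ell\cdot\mathrm{Id},\qquad |\nabla\ell|^2=\ell^2+\la v,v\ra .
\end{equation}

\begin{definition}
A \emph{Schottky polyhedron} is a set $P\subset\HH^3$ with nonempty interior whose complement is a finite union of pairwise disjoint open half-spaces.
\end{definition}

Write these half-spaces as $\{k_i<0\}$, $i=1,\dots,N$, where $k_i=\la\,\cdot\,,n_i\ra$ and $\la n_i,n_i\ra=1$. Then $k_i$ is the hyperbolic sine of the signed distance to the plane $\Pi_i=\{k_i=0\}$. Disjointness gives
\begin{equation}\label{eq:gram}
\la n_i,n_j\ra\le-1\qquad\text{and}\qquad k_j>0\ \text{ on }\Pi_i\qquad (i\ne j).
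\end{equation}

\subsection{The bottom of the spectrum and Hausdorff dimension}

Let $\lambda_0(\Gamma)$ be the bottom of the $L^2$ spectrum of $\HH^3/\Gamma$. It is the infimum of $\int|\nabla f|^2/\int f^2$ over nonzero compactly supported functions, which may be taken either smooth or Lipschitz. We use the following result of Patterson--Sullivan theory (see~\cite{Sul79,Sul87}).

\begin{theorem}\label{thm:sullivan}
Let $\Gamma$ be a non-elementary, torsion-free, convex cocompact Kleinian group, and let $\delta=\hd\Lambda(\Gamma)$. Then $\lambda_0(\Gamma)=\delta(2-\delta)$ if $\delta\ge1$, and $\lambda_0(\Gamma)=1$ if $\delta\le1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper} from Theorem~\ref{thm:neumann}]
A classical Schottky group satisfies the hypotheses of Theorem~\ref{thm:sullivan}. The complement $P$ of the half-spaces over its $2g$ disks is a fundamental polyhedron. A smooth compactly supported function on $\HH^3/\Gamma$ lifts to a smooth function whose restriction to $P$ has compact support. Hence Theorem~\ref{thm:neumann} gives $\lambda_0(\Gamma)\ge0.19=1.9\cdot(2-1.9)$, and so $\delta\le1.9$.
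\end{proof}

\subsection{Test fields}

For a positive weight $w$ and a vector field $V$ on a Riemannian manifold, put
$$
\Phi=\frac1w\dv(wV)-|V|^2 .
$$
The next lemma is the well-known vector field form of Barta's inequality~\cite{Bar}.

\begin{lemma}\label{lem:test}
Let $D$ be a region with piecewise smooth boundary and outer unit normal $\nu$. Suppose that $w$, $V$ and $F$ are locally Lipschitz on $\overline D$, and that $F$ has compact support. Then
$$
\int_D w|\nabla F|^2+\int_{\partial D}wF^2\,V\cdot\nu\ \ge\ \int_D w\,\Phi F^2 .
$$
\end{lemma}

\begin{proof}
Expand $0\le\int_D w|\nabla F+FV|^2$ and integrate the term $wV\cdot\nabla(F^2)$ by parts.
\end{proof}

\begin{remark}
If $w=1$ and $V=-\nabla\log\varphi$ with $\varphi>0$, then $\Phi=-\Delta\varphi/\varphi$. This is the continuous analogue of the quotient $(M\varphi)_i/\varphi_i$ in Collatz's inequality. As for matrices, its worst value bounds the spectrum.
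\end{remark}

\section{Partitions of Schottky polyhedra}\label{sec:partition}

Fix a Schottky polyhedron $P$. We divide it into a \emph{central tile} $P_0$ and \emph{boundary tiles} $P_1,\dots,P_N$:
$$
P_0=\{k_j\ge 1/\sqrt8\ \text{ for all }j\},\qquad
P_i=\{0\le k_i\le 1/\sqrt8,\ \ k_i\le k_j\ \text{ for all }j\}.
$$
The tiles cover $P$ and overlap only in null sets.

Fix $i\ge1$. On the half-space $\{k_i\ge0\}$ we use the coordinates
$$
X=\frac{p+\tau n_i}{\sqrt{1-\tau^2}},\qquad p\in\Pi_i,\quad 0\le\tau<1 .
$$
Here $\tau$ is the hyperbolic tangent of the distance to $\Pi_i$. The metric is $(1-\tau^2)^{-2}d\tau^2+(1-\tau^2)^{-1}g_{\Pi_i}$. If $dA$ denotes area on $\Pi_i$, then
\begin{equation}\label{eq:forms}
d\mathrm{vol}=\frac{d\tau\,dA}{(1-\tau^2)^2},\qquad
|\nabla f|^2\,d\mathrm{vol}=\Big(f_\tau^2+\frac{|\nabla_pf|^2}{1-\tau^2}\Big)d\tau\,dA .
\end{equation}

For $j\ne i$ put $\alpha_j=-\la n_i,n_j\ra\ge1$ and
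$$
\ell_j(p)=\la p,v_j\ra,\qquad v_j=\frac{n_j+\alpha_jn_i}{1+\alpha_j}\in n_i^\perp .
$$
By~\eqref{eq:gram}, $\ell_j$ is a positive linear function on $\Pi_i$. The condition $k_i\le k_j$ reads $\tau\le\la p,n_j\ra-\alpha_j\tau$, that is, $\tau\le\ell_j(p)$. Therefore
\begin{equation}\label{eq:tile}
P_i=\{0\le\tau\le w(p)\},\qquad\text{where}\quad w=\min\Big(\frac13,\ \min_{j\ne i}\ell_j\Big).
\end{equation}
Let $R_i=\{p\in\Pi_i\colon w(p)=1/3\}$. We call $\{\tau=1/3,\ p\in R_i\}$ the \emph{roof} of $P_i$. The boundary of $P_0$ is the union of the roofs.

The following lemma contains everything we need to know about the configuration of the disks.

\begin{lemma}\label{lem:disjoint}
On $\Pi_i$ we have $|\nabla\ell_j|\le\ell_j$, and $\ell_j+\ell_l\ge1$ for $j\ne l$. In particular, the sets $\{\ell_j<1/2\}$ are pairwise disjoint.
\end{lemma}

\begin{proof}
We have $\la v_j,v_j\ra=(1-\alpha_j)/(1+\alpha_j)\le0$, so the first claim follows from~\eqref{eq:linear}. Put $\gamma=-\la n_j,n_l\ra\ge1$. Then
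$$
\la v_j,v_l\ra=-\frac{\gamma+\alpha_j\alpha_l}{(1+\alpha_j)(1+\alpha_l)},
$$
and hence
$$
\la v_j+v_l,v_j+v_l\ra=-\frac{4\alpha_j\alpha_l+2\gamma-2}{(1+\alpha_j)(1+\alpha_l)}\le-1 .
$$
Applying~\eqref{eq:linear} to $\ell_j+\ell_l$ gives $(\ell_j+\ell_l)^2\ge1$.
\end{proof}

\section{The proof of the upper bound}\label{sec:proof}

In this section we prove Theorem~\ref{thm:neumann}. It is trivial if $P$ has empty interior, so let $P$ be a Schottky polyhedron and fix $f\in C_c^\infty(\HH^3)$. The estimate on the central tile produces an error term on the roofs. We then show that each boundary tile absorbs the error on its own roof.

\subsection{The central tile}

The closed disks at infinity that correspond to the removed half-spaces do not cover the sphere. A point outside all of them is represented by a future null vector $\omega$ with $\la\omega,n_i\ra>0$ for every $i$. On $\Pi_i$ define
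$$
c(p)=-\frac{\la p,\omega\ra}{\la n_i,\omega\ra},\qquad q=\frac{3-c}{3c-1}.
$$
The function $c$ is positive and linear, and its defining vector in $n_i^\perp$ has square $-1$. By~\eqref{eq:linear},
\begin{equation}\label{eq:c}
|\nabla c|^2=c^2-1,\qquad c\ge1,\qquad |q|\le1 .
\end{equation}
Put
$$
\mathcal B_i=\frac9{80}\int_{R_i}q(p)\,f(p,1/3)^2\,dA .
$$

\begin{proposition}\label{prop:central}
We have $\displaystyle\int_{P_0}|\nabla f|^2\ \ge\ 0.19\int_{P_0}f^2-\sum_{i=1}^N\mathcal B_i$.
\end{proposition}

\begin{proof}
Let $b_\omega=\log(-\la X,\omega\ra)$ be the Busemann function of $\omega$. By~\eqref{eq:linear}, $|\nabla b_\omega|=1$ and $\Delta b_\omega=2$. We apply Lemma~\ref{lem:test} on $P_0$ with weight $1$ and $V=\frac1{10}\nabla b_\omega$. Then $\Phi=0.2-0.01=0.19$.

Let $\rho$ be the distance to $\Pi_i$. Then $b_\omega=\log(c\cosh\rho-\sinh\rho)+\mathrm{const}$. On the roof of $P_i$ we have $\tanh\rho=1/3$ and $\nu=-\partial_\rho$, so
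$$
V\cdot\nu=\frac1{10}\cdot\frac{1-c/3}{c-1/3}=\frac q{10}.
$$
The area element of the roof is $\frac98\,dA$. Its contribution to the boundary term is therefore $\mathcal B_i$.
\end{proof}

\subsection{A test field on a face}

Fix $i\ge1$, and write $\Pi=\Pi_i$ and $R=R_i$. The boundary tile is thin, so it behaves like the plane $\Pi$ with the weight $w$ from~\eqref{eq:tile}. We first prove the corresponding two-dimensional inequality.

\begin{proposition}\label{prop:face}
For every compactly supported Lipschitz function $F$ on $\Pi$,
\begin{equation}\label{eq:face}
\int_\Pi w|\nabla F|^2\ \ge\ 0.21\int_\Pi wF^2+\int_R w\Big(\frac{27}{80}\,q+0.005\Big)F^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the field.} On each of the disjoint sets $\{\ell_j<1/2\}$ write $\ell=\ell_j$. Put
$$
A=\nabla\log c,\quad B=\nabla\log\ell,\quad x=|A|^2,\quad y=|B|^2,\quad z=A\cdot B,\quad e=xy-z^2 .
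$$
By~\eqref{eq:c} and Lemma~\ref{lem:disjoint},
$$
x=1-c^{-2}<1,\qquad z^2\le y\le1,\qquad e\ge0 .
$$
Let $T=yA-zB$. Then
$$
T\cdot B=0,\qquad T\cdot A=e,\qquad |T|^2=ye .
$$
By~\eqref{eq:linear}, $\nabla A=\mathrm{Id}-A\otimes A$ and $\nabla B=\mathrm{Id}-B\otimes B$. It follows that
\begin{gather*}
\dv A=2-x,\qquad \dv B=2-y,\\
\nabla y=2(1-y)B,\qquad \nabla z=(1-z)(A+B),
\end{gather*}
and therefore
$$
\dv T=y-z-e,\qquad T\cdot\nabla z=(1-z)e .
$$

Set
$$
a=\frac25,\qquad \kappa(\ell)=\frac{\log(1/(2\ell))}{30\log(3/2)},\qquad b(z)=\frac{0.7}{3-2z},
$$
and define
$$
V=\begin{cases}
aA &\text{outside all the sets }\{\ell_j<1/2\},\\[2pt]
aA+\kappa(\ell)B &\text{where } 1/3\le\ell<1/2,\\[2pt]
aA+\frac1{30}B+b(z)T &\text{where } \ell<1/3 .
\end{cases}
$$
Since $\kappa(1/2)=0$ and $\kappa(1/3)=1/30$, the field $V$ is locally Lipschitz except across the curves $\{\ell=1/3\}$. These curves are disjoint circles or horocycles, and the jump $bT$ is tangent to them. The weight $w$ is continuous. So when we apply Lemma~\ref{lem:test} on both sides of these curves and add, the boundary terms cancel. It remains to bound $\Phi$ from below.

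\smallskip
\emph{Step 2: the set $R$.} Here $w=1/3$. Where $V=aA$ we have
$$
\Phi=a(2-x)-a^2x=0.24+0.56\,c^{-2}.
$$
Where $1/3\le\ell<1/2$ we have
$$
\Phi=0.24+0.56\,c^{-2}+y\,\ell\kappa'(\ell)+\kappa\,(2-y-2az-\kappa y).
$$
The last term is nonnegative, because $0\le\kappa\le1/30$ and $2-1-0.8-1/30>0$. Also $\ell\kappa'(\ell)=-1/(30\log(3/2))>-0.083$. Thus, almost everywhere on $R$,
$$
\Phi\ \ge\ 0.157+0.56\,c^{-2}\ \ge\ 0.215+\frac{27}{80}\,q,
$$
where the second inequality is Lemma~\ref{lem:poly}(i).

\smallskip
\emph{Step 3: the sets $\{\ell<1/3\}$.} Here $w=\ell$, so $\Phi=\dv V+B\cdot V-|V|^2$. The formulas of Step~1 give
\begin{align*}
\dv V+B\cdot V&=a(2-x+z)+\frac1{15}+b(y-z-e)+(1-z)b'e,\\
|V|^2&=a^2x+\frac{az}{15}+\frac y{900}+2abe+b^2ye .
\end{align*}
Put $u=3-2z\in[1,5]$. Then $b=0.7/u$ and $(1-z)b'=b(1-1/u)$. Hence
$$
\Phi=a(2-x+z)-a^2x+\frac1{15}-\frac{az}{15}-\frac y{900}+b(y-z)-(xy-z^2)\,b\Big(0.8+by+\frac1u\Big).
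$$
We now pass to the worst case. For fixed $y$ and $z$ the expression decreases in $x$, so we may set $x=1$. We may also replace $y/900$ by $1/900$. This yields
$$
\Phi\ \ge\ \frac{11}{36}+\frac{28}{75}\,z+b(y-z)-(y-z^2)\,b\Big(0.8+by+\frac1u\Big).
$$
The right side is concave in $y$. Its minimum over $z^2\le y\le1$ is therefore attained at an endpoint. In terms of $u$, its values at $y=z^2$ and at $y=1$ are, respectively,
\begin{align}
\Phi_1(u)&=\frac{11}{36}-0.14-\frac{7u}{600}+\frac{0.525}{u},\label{eq:phi1}\\
\Phi_2(u)&=\frac{11}{36}+0.3675-\frac{7u}{150}-\frac{1.435}{u}+\frac{1.4875}{u^2}.\label{eq:phi2}
\end{align}
By Lemma~\ref{lem:poly}(ii), both are at least $0.21$. So $\Phi\ge0.21$ on $\Pi\setminus R$. Together with Step~2 this proves~\eqref{eq:face}.
\end{proof}

\subsection{The boundary tiles}

\begin{proposition}\label{prop:boundary}
For $i\ge1$ we have $\displaystyle\int_{P_i}|\nabla f|^2\ \ge\ 0.19\int_{P_i}f^2+\mathcal B_i$.
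\end{proposition}

\begin{proof}
Define the following functions on $\Pi$:
\begin{equation}\label{eq:avg}
\begin{gathered}
F=\frac1w\int_0^wf\,d\tau,\qquad G=\int_0^w\frac{f^2\,d\tau}{(1-\tau^2)^2},\\
E_h=\int_0^w\frac{|\nabla_pf|^2}{1-\tau^2}\,d\tau,\qquad E_v=\int_0^wf_\tau^2\,d\tau .
\end{gathered}
\end{equation}
The function $F$ is Lipschitz and compactly supported. By~\eqref{eq:forms},
$$
\int_{P_i}f^2=\int_\Pi G,\qquad \int_{P_i}|\nabla f|^2=\int_\Pi(E_h+E_v).
$$
Lemma~\ref{lem:avg}(i) gives
$$
\int_{P_i}|\nabla f|^2\ \ge\ 0.999\int_\Pi w|\nabla F|^2+0.01\int_\Pi E_v+0.99\int_RE_v .
$$
The total coefficient of $wF^2$ on the right side of~\eqref{eq:face} is less than $1$ at every point. Multiplying it by $0.999$ therefore lowers it by at most $0.001$. Hence
\begin{equation}\label{eq:two}
\begin{split}
\int_{P_i}|\nabla f|^2\ \ge\ &\int_\Pi\big(0.209\,wF^2+0.01E_v\big)\\
&+\int_R\Big(w\Big(\frac{27}{80}\,q+0.005\Big)F^2+0.99E_v\Big).
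\end{split}
\end{equation}
By Lemma~\ref{lem:avg}(ii),
$$
0.19\,G\le0.209\,wF^2+0.0057E_v .
$$
So the first integral in~\eqref{eq:two} is at least $0.19\int_{P_i}f^2$. On $R$ we have $w=1/3$ and $|q|\le1$, and Lemma~\ref{lem:avg}(iii) gives
$$
\frac9{80}\,q\,f(p,1/3)^2\ \le\ w\Big(\frac{27}{80}\,q+\frac{27}{5600}\Big)F^2+0.9E_v .
$$
Since $27/5600<0.005$, the second integral in~\eqref{eq:two} is at least $\mathcal B_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neumann}]
Add the inequality of Proposition~\ref{prop:central} to the $N$ inequalities of Proposition~\ref{prop:boundary}. The terms $\mathcal B_i$ cancel.
\end{proof}

\begin{remark}
A compact subset of $\HH^3$ meets only finitely many members of a family of disjoint half-spaces. Theorem~\ref{thm:neumann} therefore also holds for infinite families.
\end{remark}

\section{A lower bound from the Apollonian packing}\label{sec:lower}

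We now work in the upper half-space $\{(\zeta,h)\colon\zeta\in\C,\ h>0\}$. Consider the Apollonian packing of the strip $|\operatorname{Re}\zeta|<1$. It is invariant under $\zeta\mapsto\zeta+2i$, and its disks fill the strip up to a null set.

We use two published facts. By Boyd~\cite{Boy}, the exponent of convergence of the radii in an Apollonian packing of a curvilinear triangle equals the Hausdorff dimension of the Apollonian gasket. By Vytnova and Wormell~\cite{VW}, this dimension is $1.3056\ldots$ It follows that $\sum r^{1.31}<\infty$, where the sum runs over the radii of the disks in one period of the strip.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $P_\infty$ be the region between the vertical planes $\operatorname{Re}\zeta=\pm1$ that lies above the hemispheres over all disks of the packing. This time the tiles are vertical columns. For a disk with center $\zeta_0$ and radius $r$, put $\sigma=1-|\zeta-\zeta_0|^2/r^2$. Its column is $\{\sigma>0,\ h^2\ge r^2\sigma\}$. The columns are disjoint and fill $P_\infty$ up to a null set.

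Let $s=0.655$. Define
$$
f=h^s\Big(1+\frac{r^2\sigma^2}{5h^2}\Big)
$$
over each disk, and $f=h^s$ elsewhere. This function is locally Lipschitz on $\HH^3$.

Over a column of radius $r$, each of the integrals $\int f^2$ and $\int|\nabla f|^2$ equals $\pi r^{2s}$ times a constant. To find the constants, take $r=1$. After integration in the angle, the Euclidean area element is $\pi\,d\sigma$, and $|\nabla_\zeta\sigma|^2=4(1-\sigma)$. Put
$$
I_{k,m}=\int_0^1\!\int_{\sqrt\sigma}^\infty\sigma^kh^{2s-3-2m}\,dh\,d\sigma=\frac1{(2+2m-2s)(k-m+s)} .
$$
The values we need are
$$
I_{0,0}=\frac1{0.45195},\quad I_{2,1}=\frac1{4.45195},\quad I_{3,1}=\frac1{7.14195},\quad I_{4,2}=\frac1{12.45195}.
$$
The constants for $\int f^2$ and $\int|\nabla f|^2$ are, respectively,
\begin{gather*}
I_{0,0}+\tfrac25I_{2,1}+\tfrac1{25}I_{4,2}>2.305,\\
s^2I_{0,0}-\tfrac25s(2-s)I_{2,1}+\tfrac1{25}\big((2-s)^2I_{4,2}+16I_{2,1}-16I_{3,1}\big)<0.931 .
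\end{gather*}
So on every column the Rayleigh quotient of $f$ is the same number, and this number is less than $0.404$. Since $\sum r^{2s}<\infty$, both $f$ and $\nabla f$ are square integrable over one period of $P_\infty$, and the quotient over a period is the same number.

Multiply $f$ by a slowly varying cutoff in $\log h$, and then by a slowly varying cutoff in $\operatorname{Im}\zeta$. We obtain a compactly supported Lipschitz function whose Rayleigh quotient on $P_\infty$ is still less than $0.404$. Its support meets only finitely many of the removed half-spaces. Keep a finite family of $N\ge3$ half-spaces that includes these, and shrink its members slightly so that their disks have disjoint closures. On the resulting Schottky polyhedron $P$, the quotient remains less than $0.404$.

Let $\iota_1,\dots,\iota_N$ be the reflections in the faces of $P$. The maps $\iota_1\iota_j$, $j\ge2$, generate a classical Schottky group $\Gamma$. Indeed, $\iota_1\iota_j$ sends the exterior of the $j$th disk onto the image of that disk under $\iota_1$. The manifold $\HH^3/\Gamma$ is the double of $P$. Doubling our function gives $\lambda_0(\Gamma)<0.404$, and Theorem~\ref{thm:sullivan} yields
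$$
\hd\Lambda(\Gamma)>1+\sqrt{0.596}>1.77 .\qedhere
$$
\end{proof}

\appendix
\section{Technical statements}

\begin{lemma}\label{lem:poly}
\emph{(i)} For $c\ge1$ we have $\displaystyle\frac{0.56}{c^2}-\frac{27}{80}\cdot\frac{3-c}{3c-1}\ge0.058$.

\emph{(ii)} The functions $\Phi_1$ and $\Phi_2$ of~\eqref{eq:phi1} and~\eqref{eq:phi2} are at least $0.21$ on $[1,5]$.
\end{lemma}

\begin{proof}
(i) Subtract $0.058$ from the left side and multiply by $c^2(3c-1)$. The result is
\begin{multline*}
0.1635c^3-0.9545c^2+1.68c-0.56\\
=(c-2.6)^2(0.1635c-0.1043)+0.03238c+0.145068,
\end{multline*}
which is positive for $c\ge1$.

(ii) The function $\Phi_1$ is decreasing, and $\Phi_1(5)=0.2122\ldots$ For $\Phi_2$, note that $\frac{150}7\big(\frac{11}{36}+0.1575\big)>9.92$. Hence
\begin{align*}
\frac{150}7\,u^2\big(\Phi_2(u)-0.21\big)&\ge-u^3+9.92u^2-30.75u+31.875\\
&=(u-2.46)^2(5-u)+1.617-0.0984u,
\end{align*}
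which is positive for $u\le5$.
\end{proof}

\begin{lemma}\label{lem:avg}
The functions defined in~\eqref{eq:avg} satisfy the following inequalities almost everywhere.

\emph{(i)} $0.999\,w|\nabla F|^2\le E_h+0.99E_v$ on $\Pi$, and $w|\nabla F|^2\le E_h$ on $R$.

\emph{(ii)} $G\le1.1\,wF^2+0.03E_v$ on $\Pi$.

\emph{(iii)} $|f(p,1/3)^2-F^2|\le F^2/70+8E_v$ on $R$.
\end{lemma}

\begin{proof}
(i) Differentiating $F(p)=\int_0^1f(p,tw(p))\,dt$ gives
$$
\nabla F=\frac1w\int_0^w\nabla_pf\,d\tau+\frac{\nabla w}{w^2}\int_0^w\tau f_\tau\,d\tau .
$$
By the Cauchy--Schwarz inequality,
$$
\sqrt w\,|\nabla F|\le\sqrt{1-w^2/3}\,\sqrt{E_h}+\frac{|\nabla w|}{\sqrt3}\sqrt{E_v}.
$$
Almost everywhere on $R$ we have $\nabla w=0$, which proves the second claim. In general $|\nabla w|\le w\le1/3$ by Lemma~\ref{lem:disjoint}. A second use of Cauchy--Schwarz gives
$$
w|\nabla F|^2\le\Big(1-\frac{w^2}3+\frac{w^2}{3\cdot0.99}\Big)(E_h+0.99E_v).
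$$
The first factor on the right is at most $1+1/2673<1/0.999$.

(ii) Fix $p$ and write $f=F+\tilde f$. Let $\|\cdot\|$ be the norm of $L^2(0,w)$. Since $\tilde f$ has mean zero, Poincar\'e's inequality gives $\|\tilde f\|^2\le E_v/(9\pi^2)$.

The function $m(\tau)=(1-\tau^2)^{-2}$ increases from $1$ to $81/64$ on $[0,1/3]$. So it differs from the constant $145/128$ by at most $17/128$. Its mean over $[0,w]$ is at most its mean over $[0,1/3]$, which is $\frac34\log2+\frac9{16}<1.083$. Therefore
\begin{align*}
G&=F^2\int_0^wm\,d\tau+2F\int_0^w\Big(m-\frac{145}{128}\Big)\tilde f\,d\tau+\int_0^wm\tilde f^2\,d\tau\\
&\le1.083\,wF^2+2\cdot\frac{17}{128}\sqrt w\,|F|\,\|\tilde f\|+\frac{81}{64}\|\tilde f\|^2 .
\end{align*}
The middle term is at most $0.017\,wF^2+1.04\|\tilde f\|^2$. Hence $G\le1.1\,wF^2+2.31\|\tilde f\|^2$, and $2.31/(9\pi^2)<0.03$.

(iii) On $R$, the difference $d=f(p,1/3)-F$ equals $3\int_0^{1/3}\tau f_\tau\,d\tau$. So $d^2\le E_v/9$, and
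$$
|f(p,1/3)^2-F^2|\le2|Fd|+d^2\le\frac{F^2}{70}+71d^2\le\frac{F^2}{70}+8E_v .\qedhere
$$
\end{proof}

\end{document}
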